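\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem*{main}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\weight}{wt}

\title{Deformations of septic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex surface deformation equivalent to a smooth surface of degree seven in $\PP^3$ is the minimal resolution of a septic with at most rational double points. This settles the two-dimensional version of Mori's question on smooth limits of hypersurfaces in degree seven.
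\end{abstract}
\subjclass{14J10; 14J29, 14J70}
\keywords{septic surface, smooth limit, section ring, ribbon}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A small deformation of a smooth surface of degree $d\ge5$ in $\PP^3$ is again a surface in $\PP^3$, but a smooth limit of such surfaces need not be one. Mori \cite{Mori} constructed smooth limits of hypersurfaces that are not hypersurfaces in every composite degree. He asked whether any exist in prime degree and dimension at least three. Ottem and Schreieder \cite{OS} showed that there are none for quintics of dimension at least three and for septic threefolds.

In lower dimension the answer depends on the prime. Plane quintics specialise to hyperelliptic curves \cite{Griffin}, while DeVleming and Stapleton \cite{DS} proved that smooth limits of plane septics are planar. For surfaces one has to allow rational double points, because of simultaneous resolution, and ask whether the canonical model of the limit lies in $\PP^3$. Horikawa studied degrees five and six \cite{Ho75,Ho93}, and in both the answer is negative. We treat the next degree.

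\begin{main}
Let $S$ be a compact complex surface that is deformation equivalent to a smooth surface of degree seven in $\PP^3$. Then $S$ is the minimal resolution of a surface of degree seven in $\PP^3$ with at most rational double points.
\end{main}

Equivalently, septics with at most rational double points form a connected component of the moduli space of surfaces of general type. It is irreducible of dimension $104$. To our knowledge, this was not known for any degree $d\ge5$. We make no claim about larger primes or about higher dimension.

We call a simply connected minimal surface of general type $S$ a \emph{numerical septic} if
\[ K_S\sim 3L,\qquad L^2=7,\qquad p_g(S)=20 \]
for some divisor $L$. A smooth limit of septics is a numerical septic with $h^0(L)\ge4$. The result of \cite{OS} on septic threefolds is deduced from a characterisation by numerical data of this kind, and relies on the Picard number being one. For surfaces such a characterisation fails. In Section~\ref{sec:class} we find two types:
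\begin{center}
\begin{tabular}{cll}\toprule
Type & the system $|L|$ & model\\ \midrule
I & base point free & degree $7$ in $\PP^3$\\
II & composed with a genus $4$ pencil & degree $30$ in $\PP(1,1,6,10)$\\ \bottomrule
\end{tabular}
\end{center}
Both occur, and the numbers $h^0(jL)$ do not distinguish them.

We separate the two types by first-order thickenings. A septic carries a non-split ribbon with conormal bundle $L^{-7}$, namely its first infinitesimal neighbourhood in $\PP^3$, and this property passes to limits. In Section~\ref{sec:II} we show that a surface of type II carries no such ribbon. The obstruction comes from a curve of genus two in a special fibre, whose half-canonical ring we take from \cite{CFPR}. The proof of the Theorem is completed in Section~\ref{sec:def}.

The subdivision into cases according to the map given by $|L|$ follows \cite{Ho75,OS}. Using first-order deformations of negative weight as an obstruction is a classical idea in the study of cones, see \cite{Pinkham}.

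\section{Notation and preliminary results}

\subsection{Set-up}
We work over $\CC$. Throughout, $S$ is a numerical septic with $h^0(L)\ge4$. The group $\Pic S$ is torsion free, so $L$ is unique. It descends to an ample line bundle on the canonical model $X$, also denoted by $L$. For every divisor $D$ on $S$, adjunction and the index theorem give
\begin{equation}\label{eq:num}
D^2\equiv LD \pmod 2,\qquad 7D^2\le (LD)^2.
\end{equation}
By Riemann--Roch $\chi(L)=14$, and hence by Serre duality
\begin{equation}\label{eq:RR}
h^0(L)+h^0(2L)\ge14.
\end{equation}

Write $|L|=|M|+F$, where $F$ is the fixed part, and let $\varphi\colon S\dashrightarrow W$ be the associated map onto its image. Let $\wt S\to S$ be the minimal sequence of blow-ups resolving the base points of $|M|$, and let $|\wt M|$ be the resulting free system. Since $L$ and $M$ are nef,
\begin{equation}\label{eq:chain}
7\ge LM\ge M^2\ge\wt M^2 .
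\end{equation}

\subsection{Involutions}
Suppose that $\iota$ is an involution of $S$ with $\varphi\circ\iota=\varphi$. We linearise $L$ so that all its sections are invariant, and we mark invariant parts by a superscript $+$.

\begin{lem}\label{lem:inv}
Assume that $S/\iota$ is birationally ruled. Then:
\begin{enumerate}
\item $\iota$ acts on the fibres of $L$ by $+1$ along fixed curves and by $-1$ at isolated fixed points;
\item $H^1(S,L)^+\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the fixed curve and $k$ the number of isolated fixed points. There are no invariant $2$-forms, so the holomorphic Lefschetz formula for $\OO_S$ reads $(k-K_SR)/4=1-20$. Thus $k=3LR-76$, and $LR\ge26$.

The natural action on $K_S$ is $-1$ along $R$ and $+1$ at the isolated points. Since $K_S\sim3L$, the action on $L$ is a constant sign $\varepsilon$ along $R$ and is $-\varepsilon$ at the isolated points. If $\varepsilon=-1$, then $R\le F$, which contradicts $LR>7$. This proves (1).

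The Lefschetz number of $L$ is therefore
\[ \tfrac12LR-\tfrac14K_SR-\tfrac14k=19-LR\le-7 .\]
So the invariant part of $\chi(L)$ is at most $(14-7)/2<4\le h^0(L)^+$, which gives (2).
\end{proof}

\begin{cor}\label{cor:inv}
In the situation of Lemma~\ref{lem:inv}, assume that $LF\le1$ and that $H^1(C,\wt M|_C)^+=0$ for a general $C\in|\wt M|$. Then $LF=1$, and the image $\Gamma\subset X$ of the component of $F$ of positive degree satisfies $H^1(\Gamma,L|_\Gamma)^+\ne0$.
\end{cor}

\begin{proof}
Put $\Gamma=\emptyset$ if $LF=0$, and let $\nu\colon\wt S\to X$ be the natural map. Since $q(S)=0$, restriction to $C$ shows that $H^1(\wt M)^+=0$. Hence $H^1(\nu_*\OO(\wt M))^+=0$. The sheaf $\nu_*\OO(\wt M)$ has finite colength in $\mathcal I_\Gamma\otimes L$, so $H^1(\mathcal I_\Gamma\otimes L)^+=0$. It follows that $H^1(X,L)^+=H^1(S,L)^+\neq0$ injects into $H^1(\Gamma,L|_\Gamma)^+$.
\end{proof}

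\subsection{Ribbons}\label{ssec:ribbons}
Set
\[ E(X)=\Ext^1(\Omega_X,L^{-7})\cong H^1(X,\Omega_X\otimes L^{10})^\vee .\]
By \cite[Theorem 1.2]{BE}, every element of $E(X)$ is the class of the conormal sequence
\begin{equation}\label{eq:conormal}
0\to L^{-7}\to\Omega_{\wt X}|_X\to\Omega_X\to0
\end{equation}
of a ribbon $\wt X$, that is, of a scheme in which $X$ is defined by a square-zero ideal isomorphic to $L^{-7}$.

\begin{lem}\label{lem:ribbon}
\begin{enumerate}
\item If $X\subset\PP^3$ is a septic, then $E(X)\ne0$.
\item On any ribbon $\wt X$ as above, $L$ extends to a line bundle $\wt L$. The restriction map $H^0(\wt X,\wt L^j)\to H^0(X,L^j)$ has kernel $H^0(X,L^{j-7})$, and it is bijective for $j\le6$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Euler sequence gives $H^0(T_{\PP^3}|_X(-7))=0$, so the conormal sequence of $X\subset\PP^3$ does not split.

(2) Dualising $0\to L^{-7}\to\OO_{\wt X}\to\OO_X\to0$ gives $0\to\omega_X\to\omega_{\wt X}\to\omega_X\otimes L^7\to0$, and multiplication by the ideal of $X$ maps $\omega_{\wt X}$ onto $\omega_X$. So $\omega_{\wt X}$ is invertible and restricts to $L^{10}$. The obstruction to extending a line bundle is a homomorphism from $\Pic X$ to the complex vector space $H^2(L^{-7})$. It vanishes on $L^{10}$, hence on $L$. The remaining claims follow from the sequence $0\to L^{j-7}\to\wt L^j\to L^j\to0$ and Kodaira vanishing.
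\end{proof}

\section{Numerical septics with at least four sections}\label{sec:class}

\begin{thm}\label{thm:class}
Let $S$ be a numerical septic with $h^0(L)\ge4$. Then $h^0(L)=4$ and one of the following holds.
\begin{description}
\item[Type I] The system $|L|$ is free and embeds $X$ as a septic in $\PP^3$.
\item[Type II] The system $|L|$ is composed with a fibration $f\colon S\to\PP^1$ whose fibre $G$ has genus four. This fibration has a section $\Theta$, which is a $(-2)$-curve disjoint from all other $(-2)$-curves. Let $X^\circ$ be obtained from $S$ by contracting these other curves. On $X^\circ$ all fibres are integral except one, which is a sum $\Gamma+\Gamma'$ of two integral Cartier divisors, and
\[ L\sim4G+2\Theta-\Gamma',\qquad \Gamma\Theta=\Gamma\Gamma'=L\Gamma=L\Gamma'=1,\qquad\Gamma'\Theta=0. \]
\end{description}
\end{thm}

The proof is divided according to the dimension of $W$.

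\subsection{The image is a surface}
Here $\wt M^2=\deg\varphi\cdot\deg W\le7$ and $\deg W\ge2$, so $\deg\varphi\le3$.

\subsubsection{Degree one}
We argue as in \cite{OS}. Let $\delta=\deg W$ and let $g$ be the genus of a general member of $|\wt M|$. This curve is birational to a curve of degree $\delta$, so
\[ \delta(\delta-3)\ge2g-2\ge3LM+\delta\ge4\delta .\]
Hence $\delta=7$, and equality holds here and in \eqref{eq:chain}. Then $|M|$ is free and $LF=F^2=0$, so $F=0$. A general hyperplane section of $W$ has degree $7$ and geometric genus $15$, so it is a smooth plane curve. Thus $W$ is a normal septic in $\PP^3$. As $K_S\sim\varphi^*K_W$, it is the canonical model, and $S$ is of type I.

\subsubsection{Degree three}
Now $W$ is a quadric, so $h^0(L)=4$, and $h^0(2L)\ge10$ by \eqref{eq:RR}. The number $MF=LM-M^2$ is even and at most $1$, so it vanishes. Then $F^2=LF\ge0$, and the index theorem gives $F=0$. So $|L|$ has a single simple base point, and a general $C\in|L|$ is smooth.

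The map $\varphi$ induces a triple cover $\pi\colon C\to\PP^1$. The line bundle $\theta=2L|_C$ is a theta characteristic of degree $14$ with $h^0(\theta)\ge10-4=6$. Duality gives $\pi_*\theta\cong(\pi_*\theta)^\vee(-2)$, and so
\[ \pi_*\theta\cong\OO(a)\oplus\OO(-1)\oplus\OO(-2-a)\quad\text{with } a\ge5 .\]
But then $\theta\otimes\pi^*\OO(-5)$ has a section although its degree is $-1$. This case does not occur.

\subsubsection{Degree two}
Let $\iota$ be the covering involution, which is biregular because $S$ is minimal. As $\deg W\le3$, the quotient is birationally ruled, and for general $C\in|\wt M|$ the curve $C/\iota$ has genus at most one. So $H^1(C,\wt M|_C)^+=0$. From $M^2\ge4$ and \eqref{eq:num} we get $LM\ge6$. Corollary~\ref{cor:inv} now gives $LF=1$, and then \eqref{eq:num} gives
\[ LM=6,\qquad M^2=4,\qquad MF=2,\qquad F^2=-1 .\]
In particular $|M|$ is free and $W$ is a quadric.

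A ruling of $W$ induces a pencil $|G|$ with $MG=2$. Its general member is irreducible, since $S$ is not uniruled. If $W$ is smooth, then $M\sim G_1+G_2$ with $G_i^2=0$. Both numbers $LG_i$ are even, so one of them is $2$. If $W$ is a cone, then $M-2G$ is effective, so $LG\le3$. By \eqref{eq:num} we are left with two possibilities.

\smallskip
\emph{Case $LG=2$, $G^2=0$.}
Contract the $(-2)$-curves in the fibres of $|G|$ and divide by $\iota$. We obtain a surface $B$ with quotient singularities and a fibration $g\colon B\to\PP^1$ with general fibre $\PP^1$. The invariant part of the direct image of $L$ is a divisorial sheaf $\OO_B(H)$. By Lemma~\ref{lem:inv}\,(1) the divisor $2H$ is Cartier and pulls back to $2L$. So it is $g$-ample, of degree two on the fibres. Hence a reducible fibre has exactly two components, both of multiplicity one.

On the minimal resolution of $B$ the canonical class has degree $-2$ on the fibre and non-negative degree on the exceptional curves. So both components become $(-1)$-curves, and each meets the rest of the fibre exactly once. Since the discrepancies are greater than $-1$, the class $K_B$ is negative on both. Thus $H-K_B$ is $g$-ample, and $R^1g_*\OO_B(H)=0$ by Kawamata--Viehweg vanishing.

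The rank two bundle $g_*\OO_B(H)$ is generically generated by global sections, because $\varphi$ maps $G$ onto a line. So it has no $H^1$. We conclude that $H^1(S,L)^+=0$, which contradicts Lemma~\ref{lem:inv}\,(2).

\smallskip
\emph{Case $LG=3$, $G^2=1$.}
The index theorem gives $M\sim2G$. Applying \eqref{eq:num} to $2G+\Theta$ shows that $G\Theta=0$ for every $(-2)$-curve $\Theta$. Therefore $G$ and $\Gamma\sim L-2G$ are Cartier on $X$, and $\Gamma$ is an integral Gorenstein curve of genus two. The pencil $|G|$ has one base point $P$, at which all its members are smooth. Since $\iota$ acts non-trivially on the general member, $P$ is an isolated fixed point.

By Lemma~\ref{lem:inv}\,(1), sections of $L$ vanish to even order along fixed curves, so $\iota$ acts non-trivially on $\Gamma$. The system $|M|_\Gamma|$ is free of degree two. Hence $M|_\Gamma\cong\omega_\Gamma$ and $\Gamma/\iota\cong\PP^1$. As $G\Gamma=1$, we have $h^0(G|_\Gamma)=1$. So $G|_\Gamma=P$, and some member of $|G|$ has the form $\Gamma+F'$, where $P\notin F'$.

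By Corollary~\ref{cor:inv} we have $H^1(L|_\Gamma)^+\ne0$. Since $\chi(L|_\Gamma)=0$, there is a non-zero section $s$ of $L|_\Gamma$, unique up to scalars. It vanishes at one smooth point $Q$, which is fixed by $\iota$. Then $2P\sim2Q$ and
\[ F'|_\Gamma\sim3P-Q\sim P+Q .\]
If $P\ne Q$, the divisor $P+Q$ does not move, which contradicts $P\notin F'$. So $P=Q$. At this point $\iota$ acts by $-1$ both on $L$ and on the cotangent line of $\Gamma$, so $s$ is invariant. The invariant part of the direct image of $L|_\Gamma$ is thus a line bundle on $\PP^1$ with a section. It has no $H^1$, a contradiction.

\subsection{The image is a curve}
Since $q(S)=0$, we have $M\sim rG$, where $r=h^0(L)-1\ge3$ and $|G|$ is a pencil with irreducible general member. From $r\,LG\le7$ and \eqref{eq:num} we get
\[ r=3,\qquad LG=2,\qquad G^2=0,\qquad LF=1,\qquad FG=2,\qquad F^2=-5 .\]
So $|G|$ defines a fibration $f$ of genus four, $h^0(L)=4$, and $h^0(2L)\ge10$.

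\subsubsection{All $(-2)$-curves are vertical}
Then $F$ descends to an integral Cartier divisor $\Gamma\subset X$ of arithmetic genus zero, so $\Gamma\cong\PP^1$. Let $G$ be a general fibre and put $D=\Gamma|_G$, so that $L|_G\sim D$ and $K_G\sim3D$.

If $h^0(D)=2$, then Corollary~\ref{cor:inv} applies to the relative hyperelliptic involution. This contradicts $H^1(\Gamma,L|_\Gamma)=H^1(\OO_{\PP^1}(1))=0$.

If $h^0(D)=1$, then $f_*L\cong\OO(3)$, so $h^0(2L-\Gamma)=h^0(L+3G)=7$. Hence $H^0(2L)$ maps onto $H^0(2L|_\Gamma)=H^0(\OO_{\PP^1}(2))$, and therefore onto $H^0(2L|_D)$. This gives $h^0(G,2D)=3$, whereas Riemann--Roch gives $h^0(2D)=1+h^0(D)=2$. So this case does not occur.

\subsubsection{There is a horizontal $(-2)$-curve $\Theta$}
Applying \eqref{eq:num} to $2G+\Theta$ gives $G\Theta=1$. Let $\Theta'$ be another $(-2)$-curve. Applying \eqref{eq:num} to $2G+\Theta+\Theta'$ shows that $\Theta'$ is vertical, and applying it to $3G+2\Theta+\Theta'$ shows that $\Theta\Theta'=0$. So $f$ descends to $X^\circ$, where $G$, $\Theta$ and $F$ are Cartier and $L$ is $f$-ample.

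Since $F\Theta=-3$ and $FG=2$, on $X^\circ$ we have $F=2\Theta+\Gamma$ with $\Gamma$ vertical. It satisfies $L\Gamma=\Gamma\Theta=1$, so it is integral. Write its fibre as $\Gamma+\Gamma'$. Then $L\Gamma'=1$ and $\Gamma'\Theta=0$, so $\Gamma'$ is integral and different from $\Gamma$. Moreover $L\sim4G+2\Theta-\Gamma'$, which gives $\Gamma\Gamma'=1$. Every component of any other fibre has positive degree and so meets $\Theta$. Hence the other fibres are integral, and $S$ is of type II. This proves Theorem~\ref{thm:class}. \qed

\begin{exam}\label{ex:II}
Surfaces of type II exist. Consider the hypersurface
\[ z^3+y^5+v^{10}z^2+u^{10}v^{20}+u^{29}v=0 \]
in $\PP(1,1,6,10)$, with coordinates $u,v,y,z$. It has an $A_1$ point at $u=v=0$ and is otherwise smooth along $v=0$. In the chart $v=1$ its equation is $(z^3+z^2)+y^5+(u^{10}+u^{29})=0$. The critical values of the first summand are $0$ and $4/27$, and the non-zero critical values of the last have modulus greater than $4/27$. So the origin is the only singular point in this chart.

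The blow-up of the origin with weights $(1,2,5)$ on $(u,y,z)$ resolves it. The exceptional curve $\Gamma'$ has self-intersection $-1$ and discrepancy $-3$. On the minimal resolution $S$ we thus have $K_S\sim3L$ with $L=\OO(4)-\Gamma'$. Counting monomials gives
\[ L^2=8-1=7,\qquad p_g=24-4=20,\qquad h^0(L)=4 .\]
The fibration $(u:v)$ has a section, and its fibre over $v=0$ is homeomorphic to a sphere, so $S$ is simply connected. Finally, $|L|$ is composed with this fibration.
\end{exam}

\section{Surfaces of type II}\label{sec:II}

In this section $S$ is of type II, and our aim is the following result.

\begin{thm}\label{thm:noribbon}
If $S$ is of type II, then $E(X)=0$.
\end{thm}

\subsection{Generators and an equation}
We work on $X^\circ$. Choose a coordinate $t$ on $\PP^1$ with divisor $\Gamma+\Gamma'-G_\infty$, and a rational section $\rho$ of $L$ with divisor $4G_\infty+2\Theta-\Gamma'$. Then $H^0(jL)=R_j\rho^j$, where
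\[ R_j=H^0(4jG_\infty+2j\Theta-j\Gamma')\subset\CC(X) .\]
The elements of $R_j$ without a pole along $\Theta$ are spanned by $t^j,\dots,t^{4j}$. In particular $R_1=\langle t,t^2,t^3,t^4\rangle$.

Fix an isomorphism $\OO_\Theta(\Theta)\cong\OO_{\PP^1}(-2\cdot\infty)$. A function in $H^0(nG_\infty+k\Theta)$ then restricts on $\Theta$ to a polynomial in $t$ of degree at most $n-2k$. When the pole along $\Theta$ has order exactly $k$, we call this polynomial the \emph{leading coefficient}. Such a $k$ belongs to the Weierstrass semigroup $\Sigma$ of a general fibre $G$ at $P=G\cap\Theta$.

Near $\Gamma'$ we have $L=\OO(-\Gamma')$, and so $\omega_{\Gamma'}\cong L^2|_{\Gamma'}$. Thus $\Gamma'$ is an integral Gorenstein curve of genus two, and $L|_{\Gamma'}$ is a theta characteristic with exactly one section, namely $t\rho$. By \cite[Theorem 5.2, case $A(1)$]{CFPR}, the section ring of such a theta characteristic is
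\begin{equation}\label{eq:spin}
\bigoplus_{j\ge0}H^0(\Gamma',L^j)\cong\CC[x_1,x_2,x_5]/\bigl(x_5^2-f_{10}(x_1,x_2)\bigr),\qquad\deg x_i=i .
\end{equation}
We write $\ord$ for the order of vanishing along $\Gamma'$. A function regular near $\Gamma'$ with $\ord\ge j$ has a \emph{class} in degree $j$ of the ring \eqref{eq:spin}. The class of $t$ is $x_1$.

\begin{lem}
We have $\Sigma=\langle3,5\rangle$.
\end{lem}

\begin{proof}
Since $K_G\sim6P$, the semigroup is $\langle2,9\rangle$, $\langle3,5\rangle$ or $\langle4,5,6\rangle$. In the last case $\dim R_2\le7+1$, which contradicts $h^0(2L)\ge10$.

Suppose that $2\in\Sigma$. On every fibre $h^0(P)=1$ and $h^0(2P)\le2$. For $\Gamma+\Gamma'$ this holds because the sections are constant on $\Gamma'$ and $\Gamma$ is integral of genus two. By semicontinuity $h^0(2P)=2$ on every fibre. By base change $f_*\OO(2\Theta)$ is then an extension of $\OO(-4)$ by $\OO$, so $h^0(4G+2\Theta)=6$. This line bundle is trivial on $\Gamma'$, so $h^0(L)\ge5$, a contradiction.
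\end{proof}

For a monomial $m=z^ay^bt^c$ we set
\[ \deg m=10a+6b+c,\qquad\weight m=4a+2b+c .\]

\begin{prop}\label{prop:eq}
There are functions $y\in H^0(6G_\infty+3\Theta)$ and $z\in H^0(10G_\infty+5\Theta)$, with poles of order $3$ and $5$ along $\Theta$ and leading coefficient $1$, and a constant $\gamma$, such that, with $z'=z-\gamma y^2$:
\begin{enumerate}
\item $\ord y=2$, $\ord z\ge4$, $\ord z'=5$, and the classes of $t,y,z'$ generate the ring \eqref{eq:spin};
\item the ring of regular functions on $X^\circ\setminus(G_\infty\cup\Theta)$ is $\CC[t,y,z]/(\Phi)$, where all monomials of $\Phi$ have degree at most $30$;
\item $\Phi=z'(\lambda z'+\psi)+\Phi_0$, where $\lambda\in\CC$, the polynomial $\psi$ is homogeneous of weight $5$, and all monomials of $\Phi_0$ have weight at least $10$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction of $y$.} The bundle $f_*\OO(2L)$ is an extension of a subsheaf of $\OO(2)$, given by the leading coefficients of triple poles, by $\OO(6)$. Since $h^0(2L)\ge10$, this subsheaf is $\OO(2)$. The extension splits, and we obtain $y$ with $\ord y\ge2$.

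Suppose that $\ord(y-\mu t^2)\ge3$ for some $\mu\in\CC$. Restricting to $\Gamma$ gives $3P\sim3Q$, where $Q=\Gamma\cap\Gamma'$. Adjunction gives $\omega_\Gamma\cong\OO(6P-4Q)\cong\OO(2Q)$. Then $h^0(2Q)=h^0(3Q)=2$, so $Q$ is a base point of $|3Q|=|3P|$, which is absurd. So we may take $x_2$ to be the class of $y$. In particular, the order of a polynomial in $t,y$ is the least weight of its monomials.

\emph{Construction of $z$.} By the last remark $f_*\OO(3L-3\Theta)\cong\OO(9)\oplus\OO(5)$, with $16$ sections $t^3,\dots,t^{12},ty,\dots,t^6y$. The quotient of $f_*\OO(3L-\Theta)$ by this bundle is a subsheaf of $\OO(2)$. It is all of $\OO(2)$, because $h^0(3L-\Theta)\ge19$. The extension splits, and we obtain $z$ with $\ord z\ge3$.

Up to degree four, the ring \eqref{eq:spin} equals $\CC[x_1,x_2]$. After subtracting from $z$ a combination of $t^3,ty,t^4,t^2y$, we therefore have $\ord z\ge4$ and $\ord(z-\gamma y^2)\ge5$ for some $\gamma$.

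\emph{Proof of (2).} Every element of $\Sigma$ is the pole order of exactly one monomial $z^ay^b$ with $a\le2$. Subtracting leading terms shows that $H^0(nG_\infty+k\Theta)$ is spanned by monomials $z^ay^bt^c$ with $a\le2$ and of degree at most $n$. The monomials with $a\le 2$ are linearly independent. Expressing $z^3$ in terms of them gives $\Phi$.

\emph{Proof of (1).} The divisor $L-\Gamma'\sim2(G+\Theta+\Gamma)$ has degree zero on $\Theta$ and on $\Gamma$, so it is nef. Hence $H^1(5L-\Gamma')=0$ by Kawamata--Viehweg vanishing, and $x_5$ is the class of an element of $R_5$. By (2), this element is a polynomial in $t,y,z'$. If the class of $z'$ were in $\CC[x_1,x_2]$, we could subtract from $z'$ a polynomial in $t,y$ to get a function of order at least six. Every class of degree five of a polynomial in $t,y,z'$ would then lie in $\CC[x_1,x_2]$, a contradiction.

\emph{Proof of (3).} Write $\Phi$ as a polynomial in $t,y,z'$. The ring \eqref{eq:spin} has no relation below degree ten, so every monomial $z'^ay^bt^c$ that occurs has $5a+2b+c\ge10$. Note that $z'$ is homogeneous of weight four. The only such monomials of weight less than ten are $z'^2$, $tz'^2$ and the $z'y^bt^c$ with $2b+c=5$.
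\end{proof}

\subsection{Lifting to a ribbon}
Let $\wt X$ be a ribbon on $X$ as in Section~\ref{ssec:ribbons}, and choose $\wt L$ as in Lemma~\ref{lem:ribbon}. The sections $t\rho$, $t^2\rho$, $y\rho^2$, $z\rho^3$ lift uniquely to $\wt X$. At the generic point we write their lifts as
\[ \tilde t\tilde\rho,\qquad\tilde t^2\tilde\rho,\qquad\tilde y\tilde\rho^2,\qquad\tilde z\tilde\rho^3 ,\]
which defines $\tilde t,\tilde y,\tilde z,\tilde\rho$. We say that a polynomial $h(t,y,z)$ \emph{lifts in degree $j$} if $h(\tilde t,\tilde y,\tilde z)\tilde\rho^j$ is a regular section of $\wt L^j$. This notion is compatible with sums and products.

\begin{lem}\label{lem:lift}
A monomial $m$ lifts in degree $j$ whenever $\frac14\deg m\le j\le\weight m$. The polynomial $z'$ lifts in degree five.
\end{lem}

\begin{proof}
Let $h$ be a polynomial that represents an element of $R_j$, where $j\le5$, and suppose that $t^ih$ lifts in degree $j+1$ for $i=1$ or $i=2$. We claim that $h$ lifts in degree $j$. Indeed, let $\sigma$ be the unique lift of $h\rho^j$. Lifts in degree $j+1\le6$ are also unique, so $\tilde t^i\tilde\rho\,\sigma=\tilde t^ih(\tilde t,\tilde y,\tilde z)\tilde\rho^{j+1}$. The claim follows by cancelling $\tilde t^i\tilde\rho$.

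We apply the claim to the following identities in turn, where a subscript records the degree. In each of them the right-hand side is already known to lift, and hence so does the second factor on the left.
\begin{align*}
[t]_1[t^{c+1}]_1&=[t^2]_1[t^c]_1 &&(c=2,3),\\
[t]_1[t^{c+1}y]_2&=[t^2]_1[t^cy]_2 &&(c=0,1),\\
[t]_1[t^{c+1}z]_3&=[t^2]_1[t^cz]_3 &&(c=0,1),\\
[t]_1[y^2]_3&=[y]_2[ty]_2,\\
[t^2]_1[z]_4&=[t]_1^2[z]_3,\\
[t]_1[yz]_4&=[ty]_2[z]_3,\\
[t]_1[z^2]_5&=[z]_3[tz]_3,\\
[t^2]_1[z']_5&=[t]_1^2\bigl([z]_4-\gamma[y]_2^2\bigr).
\end{align*}
This settles $z'$ and the monomials $t,y,z$.

For the other monomials we use induction. Factor $m=m_1m_2$ non-trivially. The statement for $m_1$ and $m_2$ covers every admissible $j$ except possibly $j=\lceil\frac14\deg m\rceil$. It covers this value too if $4$ divides $\deg m_1$. The monomials with no such factorisation are
\[ t^2,\ t^3,\ t^4,\ ty,\ t^2y,\ tz,\ t^2z,\ y^2,\ yz,\ z^2, \]
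and each of them appears above in degree $\lceil\frac14\deg m\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noribbon}]
We have to show that \eqref{eq:conormal} splits. The element $\Phi(\tilde t,\tilde y,\tilde z)$ lies in the ideal of $X$, so it equals $\alpha\rho^{-7}$ for some $\alpha\in\CC(X)$. If $t^i\Phi$ lifts in degree $j$, then $t^i\alpha\in R_{j-7}$.

By Proposition~\ref{prop:eq}, all monomials of $\Phi$ and of $t^2\Phi$ have degree at most $32$ and weight at least $8$. So both polynomials lift in degree eight. Thus $\alpha,t^2\alpha\in R_1$, that is,
\[ \alpha\in\langle t,t^2\rangle .\]
The monomials of weight five are $t^5,t^3y,ty^2,tz$, and they lift in degree five, as does $z'$. The monomials of $\Phi_0$ occur in $\Phi$, so they have degree at most $30$ and lift in degree ten. By Proposition~\ref{prop:eq}\,(3), $\Phi$ lifts in degree ten. Hence $\alpha\in R_3$ and $\ord\alpha\ge3$. It follows that $\alpha=0$.

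So $t,y,z\mapsto\tilde t,\tilde y,\tilde z$ defines a homomorphism $s$ from $\CC(X)$ to the local ring of $\wt X$ at its generic point, lifting the identity. It gives a rational retraction $r\colon\Omega_{\wt X}|_X\dashrightarrow L^{-7}$ of \eqref{eq:conormal} with $r(d\,s(u))=0$ for all $u\in\CC(X)$. As $X$ is normal, it suffices to show that $r$ is regular at the generic point $\xi$ of every curve in $X$. This holds if $\Omega_{X,\xi}$ is generated by differentials of functions $u$ such that $s(u)$ is regular at $\xi$.

We find such functions among the quotients of monomials that lift in the same degree, with denominator non-zero at $\xi$. On $X$ the section $[t]_1=t\rho$ vanishes only along $\Gamma$ and $G_\infty$.
\begin{itemize}
\item For a curve other than $\Gamma$ and $G_\infty$, take $t=[t^2]_1/[t]_1$, $y/t^2=[y]_2/[t]_1^2$ and $z/t^4=[z]_4/[t]_1^4$.
\item For $G_\infty$, take $1/t=[t^3]_1/[t^4]_1$ and $y/t^6=[t^2y]_2/[t^4]_1^2$.
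\item For $\Gamma$, take $t=[ty]_2/[y]_2$ and $y=[y^2]_3^2/[y]_2^3$.
\end{itemize}
Away from the fibres over $0$ and $\infty$, the differentials generate by Proposition~\ref{prop:eq}\,(2). Along $\Gamma'$, $G_\infty$ and $\Gamma$, the first function listed is a uniformiser and the second is non-constant on the curve. For $\Gamma'$ this is Proposition~\ref{prop:eq}\,(1), and on the other two curves the second function has a triple pole at $P$. So $r$ is regular and \eqref{eq:conormal} splits.
\end{proof}

\section{Deformations}\label{sec:def}

\begin{proof}[Proof of the Theorem]
Let $\mathcal S\to T$ be a smooth proper family of surfaces over a connected complex manifold, and suppose that one fibre is a numerical septic of type I. We must show that all fibres are. They are all simply connected, with $K^2=63$, $p_g=20$ and canonical class divisible by three. So they are numerical septics. By the exponential sequence, locally over $T$ the bundles $L_\tau$ are the restrictions of a line bundle $\mathcal L$ on $\mathcal S$. Let $T_{\mathrm I}\subset T$ be the set of points whose fibre is of type I.

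The set $T_{\mathrm I}$ is open. Indeed, $H^1(L_\tau)=0$ for $\tau\in T_{\mathrm I}$, so the four sections of $L_\tau$ extend to nearby fibres, where they still have no common zero. By Theorem~\ref{thm:class} these fibres are of type I.

Now let $\tau_0$ lie in the closure of $T_{\mathrm I}$. By semicontinuity $h^0(L_{\tau_0})\ge4$, so $S_{\tau_0}$ is of type I or II. Near $\tau_0$ the canonical models form a flat family $\mathcal X\to T$. The bundle $\mathcal L$ descends to $\mathcal X$, because all its large powers are relatively generated. Locally $\mathcal X$ is a hypersurface in $\CC^3\times T$, and the presentation $0\to\OO\to\OO^3\to\Omega_{\mathcal X/T}\to0$ remains exact on the fibres. Hence $\Omega_{\mathcal X/T}$ is flat over $T$, and
\[ \dim E(X_\tau)=h^1(\Omega_{X_\tau}\otimes L_\tau^{10}) \]
is upper semicontinuous. By Lemma~\ref{lem:ribbon}\,(1) we get $E(X_{\tau_0})\ne0$, so Theorem~\ref{thm:noribbon} excludes type II. Thus $T_{\mathrm I}$ is also closed, and $T_{\mathrm I}=T$.
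\end{proof}

\begin{cor}
The surface of Example~\ref{ex:II} is homeomorphic to a smooth septic in $\PP^3$, and its canonical class has the same divisibility, but the two surfaces are not deformation equivalent.
\end{cor}

\begin{proof}
Both are simply connected with $K^2=63$ and $p_g=20$. So their intersection forms are odd, indefinite and isomorphic, and Freedman's theorem \cite{Freedman} gives the homeomorphism. In both cases $K\sim3L$ with $L$ primitive. The last claim follows from the Theorem.
\end{proof}

\end{document}
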